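\documentclass[12pt]{article}

\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{qu}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmq}{Remark}

\title{Topological generators and Polish groups\\ without closed subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

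\begin{document}
\maketitle

\begin{abstract}
We construct an uncountable Polish group in which every nontrivial element generates a dense subgroup. It has no closed subgroups besides the two obvious ones, which answers a question of Gelander and Le Ma\^itre in a strong form. The group can be chosen zero-dimensional or contractible, and in both cases it is the additive group of a Polish field in which the integers are dense.

We also construct Polish Tarski monsters: for every large prime $p$, there is an uncountable Polish group whose nontrivial proper closed subgroups all have order $p$. In particular, an uncountable Polish group need not contain an infinite abelian subgroup. These groups come from a completion theorem which applies to every countable group admitting a non-discrete Hausdorff group topology.
\end{abstract}

\section{Introduction}

A subset of a topological group either generates a dense subgroup or lies in a proper closed subgroup, and the classical theorems say that the first case is the typical one. By Kronecker's theorem, almost every element of a torus is a topological generator. Schreier and Ulam proved that almost every pair in a connected compact metrizable group generates a dense subgroup \cite{SU35}.

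The word ``almost'' cannot be dropped from these statements, because such groups have many closed subgroups. More generally, every non-discrete locally compact group contains a nontrivial one-parameter subgroup or an infinite profinite subgroup. By a theorem of Zelmanov \cite{Zel92}, it therefore contains an infinite abelian subgroup. (All topological groups in this paper are Hausdorff.)

Gelander and Le Ma\^itre \cite{GLM17} compared topological generation in locally compact groups and in \textbf{Polish groups}, that is, separable completely metrizable groups. They introduced the \textbf{infinitesimal rank} $t_I(G)$, the least $n$ such that topologically generating $n$-tuples can be found arbitrarily close to the identity. Building on work of Stevens \cite{Ste86}, they found a totally disconnected Polish group with $t_I(G)=1$. They also found a connected Polish group whose locally compact subgroups are all discrete, and asked whether the discrete ones can be avoided too.

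\begin{qu}[{\cite[Question 6.3]{GLM17}}]\label{qu:GLM}
Can a nontrivial Polish group have no nontrivial locally compact closed subgroup?
\end{qu}

Behind this lies a more basic problem: must an infinite Polish group have \emph{any} closed subgroup other than itself and the trivial group? Our first result settles both.

\begin{thm}[see Corollary \ref{cor:zerodim} and Theorem \ref{thm:connected}]\label{thm:A}
There is an uncountable Polish group $G$ whose only closed subgroups are the trivial group and $G$. Equivalently, every nontrivial element of $G$ is a topological generator. One can choose $G$ to be zero-dimensional, and one can choose it to be contractible.
\end{thm}

Such a group has infinitesimal rank $1$, so the zero-dimensional example strengthens \cite[Theorem 1.9]{GLM17}. Since the identity component is a closed subgroup, a group as in Theorem \ref{thm:A} is either totally disconnected or connected, and we see that both cases occur.

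The difficulty is to have completeness and metrizability at the same time. A dense cyclic subgroup of the circle is metrizable and has no nontrivial proper closed subgroup. The complete non-metrizable topology on $\Z$ without continuous characters found by Zelenyuk and Protasov \cite{ZP91} has none either. But these groups are countable. A non-discrete Polish group has continuum many elements, each of which must be made a generator, and Baire category arguments only take care of a comeager set of them.

In our examples there is an algebraic reason why all nonzero elements behave alike: they are additive groups of \textbf{Polish fields}, that is, topological fields with a Polish topology.

\begin{thm}[see Theorems \ref{thm:field} and \ref{thm:connected}]\label{thm:B}
The field $\C$ admits a zero-dimensional Polish field topology in which $\Z$ is dense. There is also a contractible Polish field of characteristic zero in which $\Z$ is dense.
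\end{thm}

Let us now turn to non-abelian groups. For a prime $p$, a \textbf{Tarski monster} of exponent $p$ is an infinite group whose nontrivial proper subgroups all have order $p$. Olshanskii proved that they exist for all large $p$ \cite{Ols82}. Call a group \textbf{topologizable} if it carries a non-discrete group topology. Morris and Obraztsov found topologizable groups whose proper subgroups are all finite \cite{MO98}, and the case of bounded exponent was settled as follows.

\begin{thm}[Klyachko--Olshanskii--Osin, {\cite[Theorem 1.4]{KOO13}}]\label{thm:KOO}
For every sufficiently large prime $p$, there is a topologizable Tarski monster of exponent $p$.
\end{thm}

Tarski monsters are $2$-generated, so these examples are again countable. We show that they can be completed without creating any new kind of closed subgroup.

\begin{thm}[see Theorem \ref{thm:monster}]\label{thm:C}
For every sufficiently large prime $p$, there is an uncountable Polish group $G$ of exponent $p$ whose nontrivial proper closed subgroups all have order $p$. Any two non-commuting elements generate a dense subgroup of $G$, and every abelian subgroup of $G$ has order at most $p$.
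\end{thm}

So Zelmanov's theorem has no analogue for non-discrete Polish groups. To our knowledge, these are the first uncountable Polish groups without infinite abelian subgroups. They also answer a second question of \cite{GLM17}, which asks for groups of ``non-QNA rank'' greater than $1$: in $G$, one small element generates a small subgroup, while two small elements can generate a dense one.

Theorem \ref{thm:C} requires no small cancellation theory beyond Theorem \ref{thm:KOO}. It follows from a general result (Theorem \ref{thm:completion}): every countable topologizable group $\Gamma$ is dense in an uncountable Polish group which inherits both the laws of $\Gamma$ and its generation properties. The idea is to add, one at a time, elements $s_n\in\Gamma$ which are destined to converge to the identity. We choose $s_n$ so generically that replacing it by $1$ respects all short computations. What counts as short is decided after the previous steps, so a word which is needed at one step can be treated as a single operation at all later steps.

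Choosing a null sequence generically goes back to Markov \cite{Mar46}, and to Mutylin \cite{Mut66} and Kiltinen \cite{Kil68} in the case of fields. Splitting an arbitrary element into a head, which is treated by hand, and a tail, which the treatment barely moves, is inspired by Read's operator without invariant closed subsets \cite{Rea88}. The contractible example borrows two further ideas: completion by very fast approximation, as in Gonchar's class of functions with rapid rational approximation \cite{Gon72}, and almost multiplicative norms on polynomials, as in Enflo's work \cite{Enf87}.

\medskip

Here is the plan of the paper. Section \ref{sec:towers} sets up the completion procedure. Section \ref{sec:monsters} applies it to groups and proves Theorem \ref{thm:C}. Section \ref{sec:field} applies it to the algebraic numbers and answers Question \ref{qu:GLM}. The contractible example is built in Section \ref{sec:connected}. In Section \ref{sec:remarks} we show that every non-QNA rank occurs, and we ask two questions.

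\section{Basic results about towers}\label{sec:towers}

We describe a way of completing a countable set, together with some operations on it.

\begin{defn}
A \textbf{tower} on a countable set $M$ consists of finite sets $D_0\subseteq D_1\subseteq\cdots$ with union $M$ and, for every $n\geq1$, of two maps
$$\rho_n:D_n\to M\quad\text{and}\quad h_n:D_n\to\{0,\dots,n\}$$
such that $\rho_n(a)=a$ and $h_n(a)=n$ for all $a\in D_{n-1}$.
\end{defn}

In the applications $\rho_n$ is a partial homomorphism, and $h_n(a)$ counts how many more operations can be performed on $a$ without leaving the domain of $\rho_n$.

Fix a tower and a new symbol $*$, and put $h_n(*)=0$. We map $D_n\cup\{*\}$ to $D_{n-1}\cup\{*\}$ by sending $a$ to $\rho_n(a)$ if $a\in D_n$ and $\rho_n(a)\in D_{n-1}$, and to $*$ otherwise. Let $X$ be the inverse limit of these finite sets. A point $x=(x_n)_{n\geq0}$ of $X$ is a \textbf{thread} if $h_n(x_n)\to\infty$; in particular $x_n\in D_n$ for all large $n$. We write $\widehat M$ for the set of threads. Since $x_n$ determines all the earlier coordinates, we have the following.

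\begin{enumerate}
\item[(T1)] Two distinct threads differ at all large levels $n$.
\item[(T2)] A sequence $(a_n)_{n\geq N}$ such that $a_n\in D_n$, $\rho_{n+1}(a_{n+1})=a_n$ and $h_n(a_n)\to\infty$ is the tail of a unique thread.
\end{enumerate}

By (T2) we may identify each $a\in M$ with the thread such that $a_n=a$ whenever $a\in D_n$. For $N,j\geq0$, let
$$Z(N,j)=\{x\in X: h_n(x_n)\geq j\text{ for all }n>N\}.$$
We refine the inverse limit topology of $X$ by declaring these sets open, and give $\widehat M$ the induced topology.

\begin{lem}\label{lem:space}
The space $\widehat M$ is Polish and zero-dimensional. Moreover:
\begin{enumerate}[(1)]
\item For every neighborhood $U$ of a thread $x$ there is $j$ such that, for all large $N$, every thread $y\in Z(N,j)$ with $y_N=x_N$ belongs to $U$.
\item For every thread $x$ we have $x_n\to x$. In particular $M$ is dense in $\widehat M$.
\item If $e\in D_0$ and $s_n\in D_n$ satisfy $\rho_n(s_n)=e$ and $h_n(s_n)=n$ for all $n\geq1$, then $s_n\to e$.
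\end{enumerate}
\end{lem}

\begin{proof}
The sets $Z(N,j)$ are closed in the compact metrizable space $X$, and declaring countably many closed sets open keeps a topology Polish \cite[Lemmas 13.2 and 13.3]{Kec95}. The new topology has a subbasis of clopen sets, and $\widehat M=\bigcap_j\bigcup_N Z(N,j)$ is a $G_\delta$ for it. This proves the first assertion.

It suffices to check (1) for subbasic sets $U$. If $y_N=x_N$, then $y$ and $x$ agree at all levels up to $N$. So (1) is clear for cylinder sets, and for $U=Z(N_0,j)$ it holds as soon as $N\geq N_0$.

The element $y=x_N$ of $M$ satisfies $y_N=x_N$ and $y\in Z(N,N)$, so (2) follows from (1). Likewise $y=s_{N+1}$ satisfies $y_N=e$ and $y\in Z(N,N)$, which gives (3).
\end{proof}

For a tuple $\bar x=(x^1,\dots,x^r)$ of threads, we write $\bar x_n=(x^1_n,\dots,x^r_n)$.

\begin{defn}
A partial map $f$ from $M^r$ to $M$ is \textbf{admissible at level} $n$ if the following holds. Whenever $\bar a=(a_1,\dots,a_r)\in D_n^r$ is such that $h:=\min_i h_n(a_i)\geq1$ and $f(\rho_n(\bar a))$ is defined, then $f(\bar a)$ is defined, belongs to $D_n$, and satisfies
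$$\rho_n(f(\bar a))=f(\rho_n(\bar a))\quad\text{and}\quad h_n(f(\bar a))\geq h-1.$$
\end{defn}

\begin{lem}\label{lem:operations}
Let $f$ be a partial map from $M^r$ to $M$.
\begin{enumerate}[(1)]
\item Suppose that $f$ is admissible at all levels $n>N$. Let $\bar x$ be a tuple of threads in $Z(N,j+1)$ such that $f(\bar x_N)$ is defined. Then $(f(\bar x_n))_{n>N}$ is the tail of a thread $f(\bar x)\in Z(N,j)$. If $f(\bar x_N)\in D_N$, then $f(\bar x)_N=f(\bar x_N)$.
\item Suppose that $f$ is admissible at all large levels. Then $\bar x\mapsto f(\bar x)$ is a continuous extension of $f$ to the set of those $\bar x\in\widehat M^r$ for which $f(\bar x_n)$ is defined for all large $n$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), no entry of $\bar x_n$ equals $*$ for $n\geq N$, so $\rho_n(\bar x_n)=\bar x_{n-1}$ for $n>N$. By induction on $n>N$, admissibility shows that $f(\bar x_n)$ is defined, lies in $D_n$, is sent to $f(\bar x_{n-1})$ by $\rho_n$, and satisfies $h_n(f(\bar x_n))\geq\min_i h_n(x^i_n)-1$. We conclude by (T2).

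In (2), the thread $f(\bar x)$ exists by (1). Let $U$ be a neighborhood of $f(\bar x)$, and let $j$ be given by Lemma \ref{lem:space}(1). If $N$ is large, then $f(\bar x)_N=f(\bar x_N)$, and the tuples $\bar y$ of threads in $Z(N,j+1)$ with $\bar y_N=\bar x_N$ form a neighborhood of $\bar x$. For such $\bar y$, part (1) gives $f(\bar y)\in Z(N,j)$ and $f(\bar y)_N=f(\bar x)_N$. Hence $f(\bar y)\in U$.
\end{proof}

\section{Polish Tarski monsters exist}\label{sec:monsters}

The goal of this section is the following completion theorem. Its hypothesis is also necessary, since a dense subgroup of a non-discrete group is non-discrete.

\begin{thm}\label{thm:completion}
Let $\Gamma$ be a countable topologizable group. Then $\Gamma$ is a dense subgroup of an uncountable zero-dimensional Polish group $G$ with the following property. To each $x\in G$ is attached a sequence $(x_n)$ in $\Gamma$, defined for all large $n$, which converges to $x$ and is eventually equal to $x$ when $x\in\Gamma$, in such a way that:
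\begin{enumerate}[(i)]
\item for all $x,y\in G$, we have $(xy)_n=x_ny_n$ for all large $n$;
\item if $x\neq y$, then $x_n\neq y_n$ for all large $n$;
\item if $y,x^1,\dots,x^r\in G$ and $y_n\in\la x^1_n,\dots,x^r_n\ra$ for infinitely many $n$, then $y\in\overline{\la x^1,\dots,x^r\ra}$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $\Gamma=\{g_1,g_2,\dots\}$ and fix a non-discrete group topology $\tau$ on $\Gamma$. For $u$ in the free product $\Gamma*\la T\ra$ of $\Gamma$ with an infinite cyclic group, and for $s\in\Gamma$, let $u(s)\in\Gamma$ be obtained by substituting $s$ for $T$.

We build a tower on $\Gamma$, along with finite sets $O_0\subseteq O_1\subseteq\cdots$ of group words. Let $D_0=\{1\}$, and let $O_0$ consist of the words for the product and the inverse. Suppose that $D_{n-1}$ and $O_{n-1}$ are given. As $D_{n-1}$ is finite, there is a finite set $O_n\supseteq O_{n-1}$ such that
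\begin{equation}\label{eq:words}
\text{if $r\leq n$, $\bar a\in D_{n-1}^r$ and $b\in D_{n-1}\cap\la\bar a\ra$, then $b=w(\bar a)$ for some $w\in O_n$.}
\end{equation}
Define finite subsets $W_0\subseteq\cdots\subseteq W_n$ of $\Gamma*\la T\ra$ by
$$W_0=D_{n-1}\cup\{g_n,T\},\qquad W_{i+1}=W_i\cup\{w(\bar u): w\in O_n,\ \bar u\text{ a tuple from }W_i\}.$$
The maps $s\mapsto u(s)$ are $\tau$-continuous, and $\tau$ is Hausdorff. So the elements $s\in\Gamma$ such that
$$u(1)\neq v(1)\ \Longrightarrow\ u(s)\neq v(s)\qquad\text{for all }u,v\in W_n$$
form a $\tau$-neighborhood of $1$. Pick $s_n\neq1$ in this neighborhood, and set
$$D_n=\{u(s_n):u\in W_n\},\qquad\rho_n(u(s_n))=u(1),$$
$$h_n(a)=n-\min\{i: a=u(s_n)\text{ for some }u\in W_i\}.$$
The map $\rho_n$ is well defined by the choice of $s_n$, and we obtain a tower. Since both substitutions are homomorphisms, every word in $O_n$ is admissible at level $n$.

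Let $G=\widehat\Gamma$. By Lemma \ref{lem:operations}(2), the product and the inverse extend continuously to $G$, and they are computed coordinatewise at all large levels. So $G$ is a zero-dimensional Polish group satisfying (i), and (ii) is (T1). By Lemma \ref{lem:space} we have $x_n\to x$ for all $x\in G$, and $s_n\to1$. Thus $G$ is non-discrete, and by Baire's theorem it is uncountable.

Let us prove (iii). Let $U$ be a neighborhood of $y$, and let $j$ be given by Lemma \ref{lem:space}(1). Choose $N\geq r$ such that $y_N\in\la\bar x_N\ra$, so large that the conclusion of that lemma holds and that $x^1,\dots,x^r\in Z(N,j+1)$. By \eqref{eq:words} there is $w\in O_{N+1}$ with $w(\bar x_N)=y_N$. However long this word may be, it is admissible at every level $n>N$. By Lemma \ref{lem:operations}(1), the sequence $(w(\bar x_n))_{n>N}$ is the tail of a thread in $Z(N,j)$ whose $N$-th coordinate is $y_N$. This thread lies in $U$, and by (i) it is the value of $w$ at $\bar x$ in the group $G$. So $U$ meets $\la x^1,\dots,x^r\ra$.
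\end{proof}

\begin{rmq}
By (i) and (ii), the group $G$ embeds as an abstract group into every nonprincipal ultrapower of $\Gamma$ over $\N$. Hence $G$ and $\Gamma$ satisfy the same universal sentences, and in particular the same laws.
\end{rmq}

\begin{thm}\label{thm:monster}
For every sufficiently large prime $p$, there is an uncountable zero-dimensional Polish group $G$ of exponent $p$ such that $\la x,y\ra$ is dense in $G$ whenever $x\neq1$ and $y\notin\la x\ra$. Every proper closed subgroup and every abelian subgroup of $G$ has order $1$ or $p$, and $t_I(G)=2$.
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:completion} to the group $\Gamma$ of Theorem \ref{thm:KOO}. By the remark, $G$ has exponent $p$. Let $x\neq1$ and $y\notin\la x\ra$. By (i) and (ii), for all large $n$ we have
$$x_n\neq1\quad\text{and}\quad y_n\notin\{1,x_n,\dots,(x_n)^{p-1}\}.$$
Then $\la x_n,y_n\ra$ has more than $p$ elements, so it equals $\Gamma$. By (iii) the closure of $\la x,y\ra$ contains $\Gamma$, hence is $G$.

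It follows that every subgroup of $G$ is trivial, of order $p$, or dense. An abelian subgroup cannot be dense because $\Gamma$ is not abelian. Finally, $G$ is not monothetic, while every neighborhood of the identity is infinite and so contains a pair $x,y$ as above. Thus $t_I(G)=2$.
\end{proof}

\section{The integers are dense in a Polish field}\label{sec:field}

We first explain why fields are relevant to Question \ref{qu:GLM}.

\begin{lem}\label{lem:subgroups}
Let $K$ be a topological field of characteristic zero in which $\Z$ is dense. Then the closed subgroups of $(K^d,+)$ are exactly the $K$-linear subspaces. In particular the only closed subgroups of $(K,+)$ are $\{0\}$ and $K$. The only locally compact subgroup of $(K,+)$ is $\{0\}$.
\end{lem}

\begin{proof}
A closed subgroup containing $v$ contains the closure of $\Z v$, hence $Kv$. Conversely, a linear subspace is closed because it is defined by linear equations.

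Locally compact subgroups are closed, so it remains to see that $K$ is not locally compact. A locally compact monothetic group is discrete or compact, and $K$ is not discrete because $K\neq\Z$. If $K$ were compact, there would be a neighborhood $V$ of $0$ with $1\notin KV$. This forces $V=\{0\}$, a contradiction.
\end{proof}

\begin{thm}\label{thm:field}
Let $A_0,A_1,\dots$ be infinite sets of algebraic numbers. There is a zero-dimensional Polish field $K\supseteq\overline\Q$, isomorphic to $\C$ as an abstract field, in which every $A_i$ is dense.
\end{thm}

\begin{proof}
Write $M=\overline\Q=\{g_1,g_2,\dots\}$, and let $(i_n,q_n)_{n\geq1}$ list every element of $\N\times M$ infinitely often. Let $\Omega$ be an algebraic closure of $M(T)$. For each $s\in M$, evaluation at $s$ extends from $M[T]$ to a homomorphism $\pi_s:\cO_s\to M$, where $\cO_s$ is a valuation ring of $\Omega$ with maximal ideal $\ker\pi_s$. The ring $\cO_s$ is integrally closed in $\Omega$ (see \cite[5.18--5.21]{AM69}).

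Every nonzero $u\in\Omega$ is a unit of $\cO_s$ for all but finitely many $s$. Indeed, $u$ and $u^{-1}$ are roots of monic polynomials over $M(T)$, so both lie in $\cO_s$ unless $s$ is a pole of one of the coefficients.

We build a tower on $M$, starting from $D_0=\{0,1\}$. Given $D_{n-1}$, define finite subsets $W_0\subseteq\cdots\subseteq W_n$ of $\cO_0$ as follows. Let $W_0=D_{n-1}\cup\{g_n,T\}$, and obtain $W_{i+1}$ by adding to $W_i$:
\begin{itemize}
\item the sums, differences and products of two elements of $W_i$;
\item the inverses of the elements $u\in W_i$ with $\pi_0(u)\neq0$;
\item the roots in $\Omega$ of the monic polynomials of degree at most $n$ with coefficients in $W_i$.
\end{itemize}
For all but finitely many $s$, the set $W_n$ is contained in $\cO_s$ and $\pi_s$ is injective on it. Choose such an $s=s_n$ in the infinite set $A_{i_n}-q_n$. Put $D_n=\pi_{s_n}(W_n)$ and, for $u\in W_n$,
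$$\rho_n(\pi_{s_n}(u))=\pi_0(u),\qquad h_n(\pi_{s_n}(u))=n-\min\{i:u\in W_i\}.$$
This defines a tower for which addition, subtraction, multiplication and inversion are admissible at every level.

By Lemmas \ref{lem:space} and \ref{lem:operations}, $K=\widehat M$ is a zero-dimensional Polish commutative ring in which $M$ is dense. If $x\neq0$, then $x_n\neq0$ for all large $n$ by (T1). So inversion extends continuously to $K\setminus\{0\}$, and $K$ is a Polish field. By Lemma \ref{lem:space}(3) we have $s_n\to0$. Given $i$ and $q\in M$, we have $q+s_n\in A_i$ for infinitely many $n$, so $q\in\overline{A_i}$. Hence every $A_i$ is dense.

Let us show that $K$ is algebraically closed. Let $P\in K[Y]$ be monic of degree $d\geq1$. For large $n$, let $P_n\in M[Y]$ be obtained by taking the $n$-th coordinate of each coefficient, and let $k_n$ be the minimum of $h_n$ on the coefficients of $P_n$. Then $k_n\to\infty$. Fix $N\geq d$ with $k_n\geq1$ for all $n\geq N$. For $n>N$, lift $P_n$ through $\pi_{s_n}$ to a monic polynomial with coefficients in the set $W_{n-k_n}$ of step $n$. The lift factors as $\prod_{l=1}^d(Y-v_l)$ with $v_l\in W_{n-k_n+1}$, and therefore
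$$P_n=\prod_{l=1}^d(Y-\pi_{s_n}(v_l)),\qquad P_{n-1}=\prod_{l=1}^d(Y-\pi_0(v_l)).$$
So every root of $P_{n-1}$ has the form $\rho_n(z)$, where $z\in D_n$ is a root of $P_n$ with $h_n(z)\geq k_n-1$. Choosing such roots successively, we get by (T2) a thread which is a root of $P$.

Finally $s_n\neq0$, because $0,T\in W_0$ and $\pi_{s_n}$ is injective on $W_n$. So $K$ is non-discrete, and has the cardinality of the continuum. By Steinitz's theorem it is isomorphic to $\C$.
\end{proof}

Taking $A_i=\Z$ and applying Lemma \ref{lem:subgroups}, we get the answer to Question \ref{qu:GLM}.

\begin{cor}\label{cor:zerodim}
There is an uncountable zero-dimensional Polish group with no nontrivial proper closed subgroup and no nontrivial locally compact subgroup.\qed
\end{cor}

\begin{rmq}
For this field, Kronecker's theorem takes a particularly simple form: a family of vectors generates a dense subgroup of $K^d$ if and only if it spans $K^d$. Hence $t_I(K^d)=d$. By using more sets $A_i$, one can also make the primes dense in $K$, and make $2$ a topological generator of $K^\times$.
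\end{rmq}

\section{A contractible group without closed subgroups}\label{sec:connected}

Towers only produce zero-dimensional spaces, so the next result needs another construction.

\begin{thm}\label{thm:connected}
There is a contractible Polish field $K$ of characteristic zero in which $\Z$ is dense. Its additive group has no nontrivial proper closed subgroup.
\end{thm}

We will obtain $K$ by completing $\Q$ with the help of a function which is an absolute value only up to constants, these constants being allowed to grow with the complexity of the arguments.

\subsection{Completing a field along a gauge}

\begin{defn}
A \textbf{filtration} of a field $F$ is a sequence of subsets $\{0,1\}\subseteq F_0\subseteq F_1\subseteq\cdots$ with union $F$ such that $F_{n+1}$ contains $x\pm y$, $xy$ and (if $y\neq0$) $x/y$, for all $x,y\in F_n$. A \textbf{gauge} on a filtered field is a function $\norm\cdot:F\to[0,\infty)$ vanishing exactly at $0$, for which there are constants $C_n$ such that for all $x,y\in F_n$,
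$$\norm{x\pm y}\leq C_n\max(\norm x,\norm y),\qquad\norm{xy}\leq C_n\norm x\norm y,\qquad\norm{x/y}\leq C_n\frac{\norm x}{\norm y}\quad(y\neq0).$$
\end{defn}

\begin{prop}\label{prop:gauge}
A countable filtered field $F$ with a gauge is a dense subfield of a Polish field $K$ with the following property: for every $m$ and every neighborhood $U$ of $0$ in $K$, there is $\delta>0$ such that $\{x\in F_m:\norm x\leq\delta\}\subseteq U$.
\end{prop}

\begin{proof}
Enlarging the constants, we may assume that $C_0\geq2$ and $C_{n+1}\geq C_n^5$. Put $\delta_n=1/C_n$. All the estimates below rest on the inequality
$$C_m^4\,\delta_{n+1}\leq\delta_n\qquad(m\leq n).$$

For a sequence $(x_n)_{n\geq0}$ in $F$, write $\Delta x_n=x_{n+1}-x_n$. Call the sequence an \textbf{approximation} if $x_0=0$ and $x_n\in F_n$ for all $n$; then $\Delta x_n\in F_{n+2}$. An approximation is \textbf{$j$-small} if $\norm{\Delta x_n}\leq\delta_{n+j}$ for all $n$. It is \textbf{rapid} if, for every $j$, this inequality holds for all large $n$. Let $U_j$ be the set of all terms of $j$-small approximations. These sets decrease with $j$, and each element of $U_j$ is the final value of an eventually constant $j$-small approximation. By inserting $m$ zeros in front of a sequence, we see that
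\begin{equation}\label{eq:delay}
\text{if $x_0=0$, $x_n\in F_{n+m}$ and $\norm{\Delta x_n}\leq\delta_{n+m+j}$ for all $n$, then all $x_n$ lie in $U_j$.}
\end{equation}
Applied to the sequence $0,x,x,\dots$, this gives
\begin{equation}\label{eq:ball}
\{x\in F_m:\norm x\leq\delta_{m+j}\}\subseteq U_j.
\end{equation}

\emph{Step 1: the $U_j$ are a basis at $0$ for a ring topology.} Let $j\geq2$, and let $(x_n)$ and $(y_n)$ be $(j+2)$-small. By induction $\norm{x_n},\norm{y_n}\leq C_{n+2}$. The elements $x_n-y_n$ and $x_ny_n$ lie in $F_{n+1}$. Their increments are $\Delta x_n-\Delta y_n$ and $y_{n+1}\Delta x_n+x_n\Delta y_n$, and both have gauge at most $C_{n+3}^3\delta_{n+j+2}\leq\delta_{n+j+1}$. By \eqref{eq:delay},
$$U_{j+2}-U_{j+2}\subseteq U_j\quad\text{and}\quad U_{j+2}U_{j+2}\subseteq U_j.$$
Given $a\in F$, choose $m$ with $a\in F_m$ and $\norm a\leq C_m$. If $(x_n)$ is $(m+j+2)$-small, then $ax_n\in F_{n+m+1}$ and $\norm{a\Delta x_n}\leq C_{n+m+2}^2\delta_{n+m+j+2}\leq\delta_{n+m+j+1}$. So $aU_{m+j+2}\subseteq U_j$.

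\emph{Step 2: this topology is Hausdorff.} Let $x\in F_m\cap U_j$ with $j\geq m+3$, and let $(x_n)$ be a $j$-small approximation which is eventually equal to $x$. The elements $y_n=x-x_n\in F_{n+m+1}$ vanish for large $n$, and $y_n=y_{n+1}+\Delta x_n$. If $\norm{y_{n+1}}\leq\delta_{n+j}$, then $\norm{y_n}\leq C_{n+m+2}\delta_{n+j}\leq\delta_{n+j-1}$. By downward induction, $\norm x=\norm{y_0}\leq\delta_{j-1}$. Hence $\bigcap_jU_j=\{0\}$.

Let $K$ be the completion of the countable metrizable topological ring $F$. It is a Polish commutative ring, and the closures $\overline{U_j}$ form a basis of neighborhoods of $0$. In view of \eqref{eq:ball}, it remains to show that $K$ is a topological field.

\emph{Step 3: rapid approximations converge in $K$.} Suppose that $\norm{\Delta x_n}\leq\delta_{n+j+1}$ for all $n\geq N$. Applying \eqref{eq:delay} with $m=1$ to the sequence $x_{\max(n,N)}-x_N$, we get $x_n-x_N\in U_j$ for all $n\geq N$. So rapid approximations are Cauchy sequences.

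\emph{Step 4: every $x\in K$ is the limit of a rapid approximation.} Write $x=\sum_{k\geq0}y^{(k)}$ with $y^{(0)}\in F$ and $y^{(k)}\in U_{2k}$ for $k\geq1$. Choose eventually constant approximations $(y^{(k)}_n)_n$ with final value $y^{(k)}$, which are $2k$-small for $k\geq1$. For $l\geq0$, put
$$x^{(l)}_n=\sum_{k=l}^ny^{(k)}_{n-k},\qquad\text{so that}\qquad x^{(l)}_0=0\quad\text{and}\quad\Delta x^{(l)}_n=\sum_{k=l}^n\Delta y^{(k)}_{n-k}.$$
Add up the terms in order of increasing $i=n-k$. By induction on $i$, the $i$-th partial sum of $x^{(l)}_n$ lies in $F_{i+1}$. Similarly the $i$-th partial sum of $\Delta x^{(l)}_n$ lies in $F_{i+3}$, and its gauge is at most $C_{i+3}$ times the largest gauge of a term. Hence $x^{(l)}_n\in F_{n+1}$, and for $l\geq4$,
$$\norm{\Delta x^{(l)}_n}\leq C_{n+3}\,\delta_{n+l}\leq\delta_{n+l-1}.$$
In particular $x^{(l)}_n\in U_{l-2}$ by \eqref{eq:delay}. Now for fixed $l\geq4$ and all large $n$,
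$$x^{(0)}_n=y^{(0)}+\cdots+y^{(l-1)}+x^{(l)}_n.$$
So $(x^{(0)}_n)$, preceded by one zero, is a rapid approximation. Its limit lies in $y^{(0)}+\cdots+y^{(l-1)}+\overline{U_{l-2}}$ for all $l\geq4$, hence equals $x$.

\emph{Step 5: inverses.} Let $x\in K\setminus\{0\}$ be the limit of a rapid approximation $(x_n)$, and choose $j\geq2$ with $x\notin\overline{U_j}$. There is $N\geq1$ such that $x_n\notin U_j$ for all $n\geq N$, and then $\norm{x_n}>\delta_{n+j}$ by \eqref{eq:ball}. Put $z_n=-1/x_n\in F_{n+1}$ for $n\geq N$, and $z_n=0$ for $n<N$. For $n\geq N$,
$$\norm{\Delta z_n}=\norm{(\Delta x_n/x_n)/x_{n+1}}\leq C_{n+2}C_{n+3}C_{n+j}C_{n+j+1}\norm{\Delta x_n}\leq C_{n+j+1}^4\norm{\Delta x_n}.$$
So $(z_n)$, preceded by one zero, is a rapid approximation. Its limit $z$ satisfies $xz=-1$, and $K$ is a field. Finally, $K^\times$ is a group with a Polish topology and a continuous multiplication, so its inversion is continuous by Montgomery's theorem \cite{Mon36}.
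\end{proof}

\subsection{A gauge on the rationals}

Let $p_0=0,p_1,p_2,\dots$ enumerate $\Q\cap[0,1]$ without repetition, and put $d(a,b)=|p_a-p_b|$ for $a,b\in\N$. Fix rationals $q_1,q_2,\dots$ such that, for every $q\in\Q$, the set $\{p_a:q_a=q\}$ accumulates at $0$.

\begin{prop}\label{prop:Qgauge}
There are a filtration $(F_n)$ of $\Q$, a gauge, a constant $C$, and rationals $s_0=0$ and $s_a\in(q_a+\Z)\setminus\{0\}$ for $a\geq1$, such that
$$s_a-s_b\in F_0\quad\text{and}\quad\norm{s_a-s_b}\leq C\,d(a,b)\qquad\text{for all }a,b\in\N.$$
\end{prop}

The $s_a$ will be chosen one by one, those not yet chosen being represented by variables. Suppose that $s_0,\dots,s_m$ are known. Let $\cR_m=\Q[T_a:a>m]$, with the convention that in this ring $T_a$ means $s_a$ when $a\leq m$.

Let $A\subseteq\N$ be a finite set containing $0,\dots,m$. For nonzero $a\in A$, let $a^-$ be the element of $\{b\in A:b<a\}$ which is $d$-closest to $a$, the smallest one in case of a tie, and let $r_a=d(a,a^-)$. The elements
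$$Y_a=T_a-T_{a^-}\qquad(a\in A,\ a>m)$$
are obtained by a triangular change of variables, so they freely generate $\Q[T_a:a\in A,\ a>m]$. On this ring we define, in multi-index notation,
$$\Big\lVert\sum_\alpha c_\alpha Y^\alpha\Big\rVert_{A,m}=\max\{r^\alpha:c_\alpha\neq0\},\qquad\norm0_{A,m}=0.$$
This is a weighted Gauss norm over the trivially valued field $\Q$, so it is multiplicative and satisfies the ultrametric inequality.

We write $u\lesssim v$ if $u\leq Cv$ for a constant $C$ which depends only on $m$ and on upper bounds for the cardinalities of the sets and the degrees of the polynomials involved. We write $u\asymp v$ if $u\lesssim v$ and $v\lesssim u$.

\begin{lem}\label{lem:norms}
Let $\{0,\dots,m\}\subseteq A\subseteq B$ be finite subsets of $\N$.
\begin{enumerate}[(1)]
\item For all $a,b\in A$, we have $\norm{T_a-T_b}_{A,m}\lesssim d(a,b)$.
\item For all $P\in\Q[T_a:a\in A,\ a>m]$, we have $\norm P_{A,m}\asymp\norm P_{B,m}$.
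\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $a>b$. If $a\leq m$, then the left side is at most $1$, and $d(a,b)$ is bounded below in terms of $m$. If $a>m$, then
$$T_a-T_b=Y_a+(T_{a^-}-T_b),\qquad r_a\leq d(a,b),\qquad d(a^-,b)\leq2d(a,b).$$
We conclude by induction on $\max(a,b)$, which takes at most $|A|$ steps.

(2) Let $\varphi:A'\to A''$ be a $2$-Lipschitz map between finite sets containing $0,\dots,m$, and suppose that it fixes $0,\dots,m$. The substitution $\varphi_*:T_a\mapsto T_{\varphi(a)}$ sends each generator $Y_a$ associated with $A'$ to $T_{\varphi(a)}-T_{\varphi(a^-)}$, whose norm is $\lesssim r_a$ by (1). Hence $\norm{\varphi_*P}_{A'',m}\lesssim\norm P_{A',m}$.

It is enough to treat the case $B=A\cup\{b\}$. We apply the above to the inclusion $A\to B$, and to the retraction $B\to A$ which sends $b$ to a closest point of $A$. Both maps are $2$-Lipschitz, and both substitutions fix $P$.
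\end{proof}

For $P\in\cR_m$, let $\norm P_m=\norm P_{A,m}$, where $A$ consists of $0,\dots,m$ and the indices of the variables occurring in $P$. Call \textbf{size} of $P$ the maximum of its degree and of its number of variables. By Lemma \ref{lem:norms}(2), polynomials of bounded size satisfy
\begin{equation}\label{eq:almost}
\norm{P\pm Q}_m\lesssim\max(\norm P_m,\norm Q_m)\quad\text{and}\quad\norm{PQ}_m\asymp\norm P_m\norm Q_m.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:Qgauge}]
Along with the $s_m$, we choose finite sets $\{-1,0,1\}=L_0\subseteq L_1\subseteq\cdots$ with union $\Q$. Let $\cP_m$ be the set of polynomials in $\cR_m$ of size at most $4^{m+1}$ with coefficients in $L_m$. Let $\sigma:\cR_m\to\cR_{m+1}$ be the substitution $T_{m+1}\mapsto s_{m+1}$. Given $s_0,\dots,s_m$ and $L_m$, we will choose $s_{m+1}$ and $L_{m+1}$ so that:
\begin{enumerate}[(a)]
\item $\norm{\sigma P}_{m+1}\asymp\norm P_m$ for all $P\in\cP_m$, with constants depending only on $m$;
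\item $\sigma(PQ\pm P'Q')\in\cP_{m+1}$ for all $P,Q,P',Q'\in\cP_m$.
\end{enumerate}

Let $P\in\cP_m$, and let $A$ consist of $0,\dots,m+1$ and the indices of the variables of $P$. Write
$$P=\sum_\alpha c_\alpha(T_{m+1})\,Y^\alpha,$$
where the $Y^\alpha$ are monomials in the $Y_a$ with $a>m+1$. This expansion is obtained by replacing each $T_a$ with a sum of distinct $Y_b$ and of one of $s_0,\dots,s_m,T_{m+1}$. Up to renaming the variables of index greater than $m+1$, there are finitely many $P\in\cP_m$ and finitely many such replacements. So only finitely many polynomials $c_\alpha\in\Q[T_{m+1}]$ occur. Choose $s_{m+1}\in q_{m+1}+\Z$ which is not a root of any nonzero one.

The map $a\mapsto a^-$ depends only on $A$, so $\sigma$ sends $Y_a$ to the corresponding generator in $\cR_{m+1}$ for every $a>m+1$. For $P\neq0$ we thus have
$$\norm{\sigma P}_{A,m+1}=\max_{c_\alpha\neq0}r^\alpha\quad\text{and}\quad\norm P_{A,m}=\max_{c_\alpha\neq0}r_{m+1}^{\nu_\alpha}r^\alpha,$$
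where $\nu_\alpha\leq4^{m+1}$ is the order of vanishing of $c_\alpha$ at $s_{(m+1)^-}$. The number $r_{m+1}$ depends only on $m$, so (a) follows from Lemma \ref{lem:norms}(2). The polynomials in (b) have size at most $4^{m+2}$, and only finitely many coefficients occur in them. So (b) holds if $L_{m+1}$ is large enough. This completes the induction.

For $P\in\cR_m$, let $P(s)\in\Q$ be its value at $T_a=s_a$. By (a) and (b), $\sigma$ sends nonzero elements of $\cP_m$ to nonzero elements of $\cP_{m+1}$. Iterating until no variable is left, we find that
\begin{equation}\label{eq:nonzero}
P(s)\neq0\quad\text{for every nonzero }P\in\cP_m.
\end{equation}
In particular $s_a\neq0$ for $a\geq1$. By (b), the sets
$$F_m=\{P(s)/Q(s):P,Q\in\cP_m,\ Q\neq0\}$$
form a filtration of $\Q$. For $x\in\Q$, take the least $m$ with $x\in F_m$, fix one representation $x=P(s)/Q(s)$ at level $m$, and put $\norm x=\norm P_m/\norm Q_m$. By \eqref{eq:nonzero}, this vanishes exactly when $x=0$. We claim that for every $n$, with constants depending only on $n$,
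\begin{equation}\label{eq:any}
\norm{P(s)/Q(s)}\asymp\norm P_n/\norm Q_n\qquad(P,Q\in\cP_n,\ Q\neq0).
\end{equation}
Indeed, let $x=P(s)/Q(s)$. Applying at most $n$ substitutions to the fixed representation of $x$, we get by (a) a representation $x=P'(s)/Q'(s)$ at level $n$ with $\norm x\asymp\norm{P'}_n/\norm{Q'}_n$. The polynomial $\sigma(PQ'-P'Q)\in\cP_{n+1}$ vanishes at $s$, so it is zero by \eqref{eq:nonzero}. Thus $\sigma P\cdot\sigma Q'=\sigma P'\cdot\sigma Q$. By \eqref{eq:almost} and (a) we obtain $\norm P_n\norm{Q'}_n\asymp\norm{P'}_n\norm Q_n$, which proves the claim.

Now let $x=P(s)/Q(s)$ and $y=P'(s)/Q'(s)$ be any two elements of $F_n$. Then $x\pm y$, $xy$ and (if $y\neq0$) $x/y$ are represented at level $n+1$ by
$$\frac{\sigma P\,\sigma Q'\pm\sigma P'\,\sigma Q}{\sigma Q\,\sigma Q'},\qquad\frac{\sigma P\,\sigma P'}{\sigma Q\,\sigma Q'},\qquad\frac{\sigma P\,\sigma Q'}{\sigma Q\,\sigma P'}.$$
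So the three gauge inequalities follow from \eqref{eq:any}, \eqref{eq:almost} and (a). Finally $T_a-T_b\in\cP_0$, so $s_a-s_b\in F_0$, and $\norm{s_a-s_b}\lesssim d(a,b)$ by \eqref{eq:any} and Lemma \ref{lem:norms}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:connected}]
Let $K$ be the Polish field which Proposition \ref{prop:gauge} associates with the gauge of Proposition \ref{prop:Qgauge}. By these two propositions, the map $p_a\mapsto s_a$ is uniformly continuous from $\Q\cap[0,1]$ to the complete group $(K,+)$. It extends to a path $\gamma:[0,1]\to K$ with $\gamma(0)=0$ and $\gamma(1)\neq0$. The homotopy $(t,x)\mapsto\gamma(t)\gamma(1)^{-1}x$ contracts $K$.

Let $q\in\Q$, and choose indices $a_k$ with $q_{a_k}=q$ and $p_{a_k}\to0$. Then $s_{a_k}=\gamma(p_{a_k})\to0$, so the integers $q-s_{a_k}$ converge to $q$. As $\Q$ is dense in $K$, so is $\Z$. The last assertion follows from Lemma \ref{lem:subgroups}.
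\end{proof}

\section{Further remarks and open questions}\label{sec:remarks}

Say that a topological group is \textbf{$n$-QNA} if every neighborhood of the identity contains all the subgroups generated by $n$ sufficiently small elements. The quasi non-archimedean groups of \cite{GLM17} are those which are $n$-QNA for every $n$. For any other group, the \textbf{non-QNA rank} is the least $n$ for which the property fails. At the end of \cite[Section 5]{GLM17}, Gelander and Le Ma\^itre ask for Polish groups where this rank exceeds $1$.

A group of exponent $p$ is $1$-QNA, since $\la x\ra\subseteq V^p$ when $1,x\in V$. So the groups of Theorem \ref{thm:monster} have non-QNA rank $2$, which is also their infinitesimal rank. If one does not ask for finite infinitesimal rank, there is a short construction for all values.

\begin{prop}
For every $d\geq2$, there is a Polish group of non-QNA rank $d$.
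\end{prop}

\begin{proof}
Golod \cite{Gol68} constructed an infinite group $\Gamma=\la g_1,\dots,g_d\ra$ whose $(d-1)$-generated subgroups are all finite. Let $B_0=\{1\}$ and $B_1=\{1,g_1^{\pm1},\dots,g_d^{\pm1}\}$. For $i\geq1$, let $B_{i+1}$ be the union of $B_iB_i$ and of the subgroups generated by $d-1$ elements of $B_i$. These sets are finite and symmetric, and $\ell(g)=\min\{i:g\in B_i\}$ is an unbounded length function on $\Gamma$.

Let $G$ be the group of sequences $(x_m)_{m\geq1}$ in $\Gamma$ with $\ell(x_m)/m\to0$, equipped with the length $\sup_m\ell(x_m)/m$. The associated left-invariant metric is complete, and the finitely supported sequences are dense. Conjugations are continuous, because an element of length less than $1/N$ is trivial in the first $N$ coordinates. So $G$ is a Polish group.

Any $d-1$ elements of length at most $\varepsilon$ generate a group of elements of length at most $2\varepsilon$. On the other hand, the $d$ generators of the $m$-th copy of $\Gamma$ have length $1/m$, and they generate an unbounded subgroup.
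\end{proof}

In Section \ref{sec:connected} we relied on the fact that inverses in a field are unique, so that they can be made to vary continuously along a path. The words used in Section \ref{sec:monsters} are not canonical in this way, and we do not know the answer to the following.

\begin{qu}
Is there a nontrivial connected Polish group of prime exponent whose proper closed subgroups are all finite?
\end{qu}

Finally, the contractible group of Theorem \ref{thm:connected} has no nontrivial continuous character. Such a character would be injective since its kernel is closed, and onto by connectedness, whereas the group is torsion-free. Glasner asked whether monothetic Polish groups without characters must be extremely amenable \cite{Gla98}, and our group provides a new test case.

\begin{qu}
Is the additive group of the field of Theorem \ref{thm:connected} extremely amenable?
\end{qu}

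\begin{thebibliography}{KOO13}

\bibitem[AM69]{AM69}
M.~F. Atiyah and I.~G. Macdonald.
\newblock {\em Introduction to commutative algebra}.
\newblock Addison-Wesley, 1969.

\bibitem[Enf87]{Enf87}
P.~Enflo.
\newblock On the invariant subspace problem for Banach spaces.
\newblock {\em Acta Math.}, 158:213--313, 1987.

\bibitem[GLM17]{GLM17}
T.~Gelander and F.~Le~Ma\^itre.
\newblock Infinitesimal topological generators and quasi non-archimedean topological groups.
\newblock {\em Topology Appl.}, 218:97--113, 2017. arXiv:1505.00415.

\bibitem[Gla98]{Gla98}
E.~Glasner.
\newblock On minimal actions of Polish groups.
\newblock {\em Topology Appl.}, 85:119--125, 1998.

\bibitem[Gol68]{Gol68}
E.~S. Golod.
\newblock Some problems of Burnside type.
\newblock In {\em Proc. Internat. Congr. Math. (Moscow, 1966)}, pages 284--289. Mir, 1968.

\bibitem[Gon72]{Gon72}
A.~A. Gonchar.
\newblock A local condition of single-valuedness of analytic functions.
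\newblock {\em Math. USSR-Sb.}, 18:151--167, 1972.

\bibitem[Kec95]{Kec95}
A.~S. Kechris.
\newblock {\em Classical descriptive set theory}, volume 156 of {\em Graduate Texts in Mathematics}.
\newblock Springer, 1995.

\bibitem[Kil68]{Kil68}
J.~O. Kiltinen.
\newblock Inductive ring topologies.
\newblock {\em Trans. Amer. Math. Soc.}, 134:149--169, 1968.

\bibitem[KOO13]{KOO13}
A.~A. Klyachko, A.~Yu. Olshanskii, and D.~V. Osin.
\newblock On topologizable and non-topologizable groups.
\newblock {\em Topology Appl.}, 160:2104--2120, 2013. arXiv:1210.7895.

\bibitem[Mar46]{Mar46}
A.~A. Markov.
\newblock On unconditionally closed sets.
\newblock {\em Mat. Sbornik}, 18(60):3--28, 1946.

\bibitem[MO98]{MO98}
S.~A. Morris and V.~N. Obraztsov.
\newblock Nondiscrete topological groups with many discrete subgroups.
\newblock {\em Topology Appl.}, 84:105--120, 1998.

\bibitem[Mon36]{Mon36}
D.~Montgomery.
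\newblock Continuity in topological groups.
\newblock {\em Bull. Amer. Math. Soc.}, 42:879--882, 1936.

\bibitem[Mut66]{Mut66}
A.~F. Mutylin.
\newblock An example of a nontrivial topologization of the field of rational numbers. Complete locally unbounded fields.
\newblock {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 30:873--890, 1966.

\bibitem[Ols82]{Ols82}
A.~Yu. Olshanskii.
\newblock Groups of bounded period with subgroups of prime order.
\newblock {\em Algebra i Logika}, 21:553--618, 1982.

\bibitem[Rea88]{Rea88}
C.~J. Read.
\newblock The invariant subspace problem for a class of Banach spaces, 2: hypercyclic operators.
\newblock {\em Israel J. Math.}, 63:1--40, 1988.

\bibitem[Ste86]{Ste86}
T.~C. Stevens.
\newblock Connectedness of complete metric groups.
\newblock {\em Colloq. Math.}, 50:233--240, 1986.

\bibitem[SU35]{SU35}
J.~Schreier and S.~Ulam.
\newblock Sur le nombre des g\'en\'erateurs d'un groupe topologique compact et connexe.
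\newblock {\em Fund. Math.}, 24:302--304, 1935.

\bibitem[Zel92]{Zel92}
E.~I. Zelmanov.
\newblock On periodic compact groups.
\newblock {\em Israel J. Math.}, 77:83--95, 1992.

\bibitem[ZP91]{ZP91}
E.~G. Zelenyuk and I.~V. Protasov.
\newblock Topologies on abelian groups.
\newblock {\em Math. USSR-Izv.}, 37:445--460, 1991.

\end{thebibliography}

\end{document}
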